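\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\p}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{\textbf{Tangent cones to semi-calibrated integral cycles are unique outside a set of codimension four}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}: \textit{Let $T$ be an integral cycle of dimension $m\geq4$ in a Riemannian manifold, semi-calibrated by a H\"older continuous form. We show that $T$ has a unique tangent cone at every point outside a set of Hausdorff dimension at most $m-4$. Nothing is assumed on the codimension, or on the multiplicities and singularities of the cones. For Cayley, coassociative and four-dimensional special Lagrangian cycles the exceptional set thus has dimension zero. The main tool is an inequality of \L ojasiewicz type that holds for arbitrary integral $2$-cycles in a sphere and is uniform with respect to the calibration.}

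\section{Introduction}

The dilations of a mass-minimizing current about one of its points converge, along subsequences, to cones. Whether the cone depends on the subsequence is one of the oldest open questions of regularity theory. Calibrated currents are a natural place to study it: they solve a first order system, and they occur as concentration sets in gauge theory \cite{Ti}, with no a priori control on their singularities. We begin with what is known.

\medskip

For two-dimensional integral cycles uniqueness holds at every point, by B. White \cite{W} in the minimizing case and by D. Pumberger and T. Rivi\`ere \cite{PR} in the semi-calibrated one. For normal cycles it fails, as C. O. Kiselman \cite{Kis} showed. C. Bellettini \cite{B1} recovered it for positive-$(1,1)$ normal cycles in almost complex manifolds, at points whose density is a limit of nearby densities. His pseudo holomorphic blow up then gave uniqueness for positive-$(p,p)$ integral cycles \cite{B2}. That method needs an almost complex structure preserving the calibrated planes, which special Lagrangian and exceptional geometries lack.

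Other results assume that one tangent cone is of a given kind. L. Simon \cite{S} treated multiplicity one cones with smooth link, by means of the \L ojasiewicz inequality. For special Lagrangians, T. Collins and Y. Li \cite{CL} treated certain cylindrical cones, and Y. Li \cite{Li} three-dimensional cones whose links have transverse double points.

With no assumption on the cone, uniqueness is known at $\mathcal H^{m-2}$-almost every point of an $m$-dimensional mass-minimizing integral current. This is due to C. De Lellis, P. Minter and A. Skorobogatova \cite{DMS} and to B. Krummel and N. Wickramasekera \cite{KW}, and was extended to semi-calibrated currents in \cite{MPSS}. Here we lower the bound on the dimension of the exceptional set by two, for every semi-calibration.

\medskip

\textbf{Setting}. Let $\mathcal M$ be a smooth Riemannian manifold and $\psi$ a locally H\"older continuous $m$-form of comass at most $1$, not necessarily closed. A locally integral $m$-current $T$ is \textit{semi-calibrated} by $\psi$ if $\psi(\vec T)=1$ holds $\|T\|$-a.e. We refer to \cite{F} for currents and to \cite{HL} for calibrations, and we write $M$ for the mass. In a chart, $T_{x,r}$ is the push-forward of $T$ by $x'\mapsto(x'-x)/r$. The tangent cone at $x$ is \textit{unique} if $T_{x,r}$ converges weakly as $r\to0$.

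\begin{thm}\label{main}
Let $T$ be a semi-calibrated locally integral $m$-current in $\mathcal M$, with $\p T=0$ and $m\geq4$. There is a set $Z$ of Hausdorff dimension at most $m-4$ such that $T$ has a unique tangent cone at every point outside $Z$. Moreover the densities of $T$ at the points outside $Z$ form a locally finite subset of $\R$.
\end{thm}

The theorem covers special Lagrangian cycles of every dimension $m\geq 4$, as well as coassociative and Cayley cycles. For a $3$-cycle $T$ it can be applied to $T\times\R$, and then leaves no exceptional point of $T$. Integrality is essential: the product of Kiselman's $2$-cycle with $\R^{m-2}$ is a calibrated normal cycle whose tangent cones are not unique along an $(m-2)$-plane. We do not know whether uniqueness can actually fail on $Z$, and we do not treat minimizers that carry no semi-calibration.

\medskip

\textbf{Sketch of the proof}. As in \cite{B1}, information at a point is drawn from nearby points of almost the same density. Suppose that, at some scale, the mass ratio is almost constant at $m-2$ affinely independent points. Then $T$ is close to the product of $\R^{m-3}$ with a $3$-dimensional cone. Slicing gives a $2$-cycle $\Si$ in a sphere, whose cone is almost calibrated by a $3$-form and whose mass computes the mass ratio of $T$ up to a quadratic error. The cycle $\Si$ solves no equation, and the $3$-form changes from one scale to the next. Uniqueness in dimension three would therefore not be enough. We need an inequality valid for \textit{all} integral $2$-cycles and \textit{all} calibrations at once. This is theorem \ref{loj}.

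To prove it, we first bound the total curvature of $\Si$ at the scale set by its failure to be calibrated (section \ref{ineq}). In section \ref{genus} we merge sheets that are closer than this scale and reconnect them, obtaining a surface of bounded genus. In section \ref{red} we compare this surface with a finite-dimensional family of almost harmonic maps. The family is definable in an o-minimal structure even when necks degenerate, thanks to a formula proved in the appendix, so that a gradient inequality of K. Kurdyka applies. In section \ref{proof} we deduce that the mass ratio decays fast enough, except on a set that at most scales lies near an $(m-4)$-plane.

\section{An inequality for integral $2$-cycles}\label{ineq}

Let $\Sp$ be the unit sphere of $\R^n$, $n\geq4$, and $\vp$ a constant $3$-form of comass at most $1$. Put $\om=\iota_x\vp$, so that $d\om=3\vp$. For an integral $2$-cycle $\Si$ in $\Sp$ set
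\[A(\Si):=\Si(\om),\qquad E(\Si):=M(\Si)-A(\Si)\geq0 .\]
Thus $E(\Si)=0$ exactly when $\vp$ calibrates the cone over $\Si$. For small $b>0$ let $L_1(b)=\log(1/b)$, $L_{i+1}=\log L_i$ and
\[h_N(b):=b\,L_1\cdots L_{N-1}L_N^2,\qquad h_N(0):=0 .\]
Near $0$ the function $h_N$ is increasing, $h_N(b/2)\geq h_N(b)/2$, $h_N(b)^2\le b$, and $h_{N+1}=o(h_N)$. Moreover $1/h_N=(1/L_N)'$ is integrable.

\begin{thm}\label{loj}
For every $n$ and $a\geq0$ there are $N\in\mathbb N$ and $b_0>0$ such that, for every constant $3$-form $\vp$ of comass at most $1$ and every integral $2$-cycle $\Si$ in $\Sp$ with $|A(\Si)-a|\leq b_0$,
\[E(\Si)^{1/2}\geq h_N\big(|A(\Si)-a|\big).\]
\end{thm}

No constant below depends on $\vp$. In this section and in the next we assume $M(\Si)\leq\Lambda$, and constants depend only on $n$ and $\Lambda$.

Define $v\times v'$ by $(v\times v')\cdot v''=\vp(v,v',v'')$, so that $|v\times v'|\leq|v\wedge v'|$. For $x\in\Sp$ and $\tau=e_1\wedge e_2$, with $e_1,e_2$ orthonormal, let $\theta(x,\tau)=(1-\vp(x,\tau))^{1/2}$. This is a Lipschitz function, being the square root of a non-negative function with bounded second derivatives. Expanding the squares we find
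\begin{equation}\label{cross}
|e_1\times e_2-x|,\quad|x\times e_1-e_2|,\quad|x\times e_2+e_1|\ \leq\sqrt2\,\theta(x,\tau).
\end{equation}
We write $\tau_x=\vec\Si(x)$ and $\theta_x=\theta(x,\tau_x)$. Then $E(\Si)=\int\theta_x^2\,d\|\Si\|$.

\begin{lem}\label{reg}
There is an integral $2$-cycle $\Si'$ in $\Sp$ with $M(\Si')\leq\Lambda$, $E(\Si')\leq E(\Si)$, $|A(\Si')-A(\Si)|\leq3E(\Si)$ and
\begin{equation}\label{ahl}
C^{-1}r^2\leq\|\Si'\|(B_r(x))\leq Cr^2\qquad(x\in\spt\Si',\ r\leq1).
\end{equation}
\end{lem}

\begin{proof}[\textbf{proof of lemma \ref{reg}}]
Minimize $M(\Si+\p W)+4M(W)$ among integral $3$-currents $W$ in $\Sp$, and put $\Si'=\Si+\p W$. We have $|A(\Si')-A(\Si)|\leq3M(W)$, so comparison with $W=0$ gives $E(\Si')+M(W)\leq E(\Si)$. Comparison with deformations shows that $\Si'$ has generalized mean curvature at most $4$ in $\Sp$. The monotonicity formula gives (\ref{ahl}).
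\end{proof}

The next estimate comes from the self-intersection of $\Si\times\Si$ along the diagonal. This idea underlies the densities of T.-C. Dinh and N. Sibony \cite{DS}, and Z. Zhang \cite{Zh} uses it to bound the genus and total curvature of pseudo holomorphic curves. We need it for cycles that are only calibrated on average.

\begin{lem}\label{tilt}
If $\Si$ satisfies (\ref{ahl}) and $E(\Si)\leq r^2\leq1$, then
\[\iint_{|x-y|<r}|\tau_x-\tau_y|^2\,d\|\Si\|(x)\,d\|\Si\|(y)\leq Cr^4 .\]
\end{lem}

\begin{proof}[\textbf{proof of lemma \ref{tilt}}]
Let $Y(x,y)=x-y+i\,x\times y\in\C^n$. Then $|x-y|\leq|Y|\leq2|x-y|$. Let $j$ be the complex structure on $\tau_x\times\tau_y$ that rotates each factor by a right angle, and put $\vartheta=\theta_x+\theta_y+|x-y|$. By (\ref{cross}) the differential $dY(e,e')=(e-i\,y\times e)-(e'-i\,x\times e')$ differs by $O(\vartheta)$ from the complex linear map
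\[L^0(e,e')=(e-ije)-(e'-ije').\]
Its linear and antilinear parts therefore satisfy $|L'-L^0|+|L''|\leq C\vartheta$.

Let $\gamma=i\p\bar\p\log(r^2+|Y|^2)$, an exact form on $\C^n$, and $R^2=r^2+|x-y|^2$. Up to constants, the eigenvalues of $\gamma$ lie between $r^2R^{-4}$ and $R^{-2}$. We have
\[Y^*\gamma=\beta_+-\beta_-+\beta+\bar\beta ,\]
where $\beta$ has type $(2,0)$, while $\beta_+=L'^*\gamma$ and $\beta_-=-L''^*\gamma$ are non-negative $(1,1)$-forms with $\tr\beta_+\leq CR^{-2}$ and $\tr\beta_-\leq C\vartheta^2R^{-2}$. The integrals of $Y^*\gamma$ on $\Si\times\{y\}$ and on $\{x\}\times\Si$ vanish, so
\[\iint\tr\beta_+=\iint\tr\beta_-\leq C .\]
The integral of $(Y^*\gamma)^2$ on $\Si\times\Si$ vanishes too. Since $\beta_-^2\geq0$ and $\beta\wedge\bar\beta\geq0$,
\[\iint\beta_+^2\leq2\iint\beta_+\wedge\beta_-\leq C\iint\Big(\tr\beta_++\frac{\theta_x^2+\theta_y^2}{R^4}\Big)\leq C .\]
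Here we used $\int R^{-4}d\|\Si\|(y)\leq Cr^{-2}$, a consequence of (\ref{ahl}). The map $e_1\wedge e_2\mapsto[e_1-ie_2]$ embeds the oriented Grassmannian in $\C\mathbb P^{n-1}$. Hence for $|x-y|<r$ we have $|\tau_x-\tau_y|^2\leq C|\Lambda^2L^0|^2\leq C(r^4|\beta_+^2|+\vartheta^2)$. Finally $\iint_{|x-y|<r}\vartheta^2\leq Cr^4$ by (\ref{ahl}).
\end{proof}

\section{Surfaces of bounded genus}\label{genus}

For a map $u$ from a closed Riemann surface to $\Sp$ we put
\[D(u):=\tfrac12\int|\nabla u|^2,\qquad A(u):=\int u^*\om,\qquad\mathcal E(u):=D(u)-A(u)\geq0.\]
The isoperimetric inequality for $2$-cycles \cite[4.2.10]{F} and approximation give, for every bounded $\R^n$-valued $H^1$ map $w$ on any closed surface,
\begin{equation}\label{iso}
|A(w)|\leq C(n)\|\nabla w\|_{L^2}^3 .
\end{equation}

\begin{Prop}\label{approx}
If $E(\Si)\leq\delta^2$ with $\delta>0$ small, there are a closed Riemann surface $S$, with at most $C$ components of genus at most $C$, and a smooth map $u:S\to\Sp$ such that $\mathcal E(u)+|A(u)-A(\Si)|\leq C\delta^2$.
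\end{Prop}

\begin{proof}[\textbf{proof of proposition \ref{approx}}]
By lemma \ref{reg} we may assume (\ref{ahl}). Dilate by $1/\delta$. The cycle now has mass $O(\delta^{-2})$, the form $\om$ is replaced by $\delta\om$, and we may commit errors of total size $O(1)$.

\medskip
\textit{Step 1: an adapted triangulation}. Fix a periodic triangulation of $\R^n$ of mesh $1/2$. We consider only the $O(\delta^{-2})$ $n$-simplices $\si$ within distance $2$ of $\spt\Si$. Let $B_\si$ be the ball of radius $20$ about the barycentre of $\si$. By (\ref{ahl}) and lemma \ref{tilt}, with $r=100\delta$, we can choose points $x_\si\in\spt\Si$ within distance $3$ of $\si$, with tangent planes $\tau_\si$, such that
\begin{equation}\label{sum}
\eps_\si^2:=\delta^2+\theta(\delta x_\si,\tau_\si)^2+\int_{B_\si}|\tau_x-\tau_\si|^2d\|\Si\|
\quad\text{satisfy}\quad\sum_\si\eps_\si^2\leq C .
\end{equation}
If $\si$ and $\si'$ touch, then $|\tau_\si-\tau_{\si'}|\leq C(\eps_\si+\eps_{\si'})$. Let $\pi_\si$ be the orthogonal projection onto $\tau_\si^\perp$.

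There is $Q=Q(n,\Lambda)$ with the following property. For every $c>0$ there is $\eps_0>0$ such that, if $\eps_\si\leq\eps_0$, then $\spt\Si\cap\frac12B_\si$ lies within distance $c$ of at most $Q$ planes parallel to $\tau_\si$. Indeed, as $\eps_\si\to0$ the cycles subconverge, together with their mass measures and supports, to a cycle with constant tangent plane. Its mass measure is invariant under translations along that plane and satisfies (\ref{ahl}), so it is carried by boundedly many planes.

Following H. Whitney \cite{Wh}, we move the vertices one at a time, by less than a small dimensional constant. We place each vertex $v$ at distance at least $c_1$ from the affine span of $P\cup\{v_1,\dots,v_i\}$, whenever $P$ is one of the planes of a simplex $\si\ni v$ with $\eps_\si\leq\eps_0$, the $v_1,\dots,v_i$ are vertices of $\si$ already placed, and $0\leq i\leq n-3$. These are boundedly many proper subspaces, so this can be done with $c_1=c_1(n,Q)$. The vertices of an $(n-3)$-face of $\si$ and the plane $P$ then project under $\pi_\si$ to the vertices of a simplex of volume at least $c_1^{n-2}/(n-2)!$. Hence the face has distance at least $5c$ from $P$, with $c=c(n,Q)$ small. This fixes $c$, and then $\eps_0$. After any translation of the triangulation by at most $c$ we have, when $\eps_\si\leq\eps_0$,
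\begin{equation}\label{far}
\operatorname{dist}\big(x+\tau_\si,\ (n-3)\text{-skeleton of }\si\big)\geq3c\qquad(x\in\spt\Si\cap\si).
\end{equation}

Call the $(n-1)$-faces $F$ \textit{walls} and the $(n-2)$-faces $G$ \textit{posts}. A $2$-plane that misses the $(n-3)$-skeleton of $\si$ is transversal to every post that it meets, since otherwise it would meet the boundary of that post. So it cuts $\si$, if at all, in a non-degenerate convex polygon. By compactness this holds uniformly for planes at distance at least $c$ from the skeleton.

For almost every translation, slicing gives integral currents $\Si_\si$, $\Si_F$, $\Si_G$ of dimensions $2$, $1$, $0$ in the faces, with $\p\Si_\si=\sum\pm\Si_F$ and $\p\Si_F=\sum\pm\Si_G$, the signs being the incidence numbers. If $\eps_\si\leq\eps_0$, let $e_\si$ be the integral of $|\tau_x-\tau_\si|^2$ over all the $\Si_F$ and $\Si_G$ in $\p\si$. Otherwise let $e_\si$ be their total mass. By the coarea formula the mean of $e_\si$ over the translations is $O(\eps_\si^2)$. Fix a translation with $\sum e_\si\leq C$.

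All the $\Si_G$ and $\Si_F$ now have mass at most a constant $N_0$. This needs proof only when $\eps_\si\leq\eps_0$. By (\ref{far}) the integer $\Si_G(1)$ is independent of the translation, so it is bounded, by averaging. At most $Ce_\si$ points of $\Si_G$ have sign opposite to the intersection sign of $\tau_\si$ with $G$. This bounds $M(\Si_G)$. If $t$ is the unit tangent of $\Si_F$ and $t_F$ the direction in which $\tau_\si$ cuts $F$, then
\begin{equation}\label{wall}
\int|t-t_F|^2d\|\Si_F\|\leq Ce_\si .
\end{equation}
So $M(\Si_F)=\int(t\cdot t_F+\frac12|t-t_F|^2)\leq CM(\p\Si_F)+Ce_\si$ is bounded as well.

From now on $\eps_\si^2$ denotes the sum of the former $\eps_{\si'}^2+e_{\si'}$ over all $\si'$ that touch $\si$, including $\si$. We still have $\sum\eps_\si^2\leq C$. Call $\si$ \textit{good} if $\eps_\si\leq\eps_1$, where the constant $\eps_1\le\eps_0$ is small enough for the arguments below. Only $O(1)$ simplices are not good.

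\medskip
\textit{Step 2: a polyhedral surface}. Call \textit{nodes} the points of the $\Si_G$, repeated according to multiplicity. Decompose each $\Si_F$ into arcs and loops \cite[4.2.25]{F}. The arcs pair the nodes on $\p F$. Discard the loops and replace each arc by a segment, which we call an \textit{edge}. In $\p\si$ each node has one incoming and one outgoing edge, so the edges form closed polygons. Fill each polygon with the cone from the barycentre of its vertices. Every edge bounds two of these discs, and the discs around a node follow the cycle of simplices around its post. We obtain an abstract closed oriented surface with a piecewise affine map $u_1$. The same construction applies to any other pairing of initial with terminal nodes in each wall, and to any other position of the nodes in their posts.

Let $\si$ be good. Then all its nodes have the sign dictated by $\tau_\si$. The projection of the $(n-3)$-skeleton divides $\tau_\si^\perp$ into chambers, and by (\ref{far}) nodes lying over different chambers have projections at least $6c$ apart. The planes over one chamber cross the same cyclic sequence $G_1,F_1,\dots,G_l,F_l$. Let $X_i$ be the set of nodes of $G_i$ over this chamber. By (\ref{wall}) the edges in $F_i$ define a bijection
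\begin{equation}\label{bij}
f_i:X_i\to X_{i+1},\qquad|\pi_\si(f_ix-x)|\leq C\eps_\si\qquad(X_{l+1}=X_1).
\end{equation}
A polygon goes several times around $\si$ if $f_l\circ\dots\circ f_1$ is not the identity. We have to remove all but boundedly many of these branch points.

\medskip
\textit{Step 3: merging}. For each post $G$ choose a simplex $\si\supset G$ and put $\tau_G=\tau_\si$, $\pi_G=\pi_\si$. For nodes $x,y$ of $G$ let $d_G(x,y)$ be the least $d$ such that $x$ and $y$ are joined by a chain of nodes of $G$ whose steps have length at most $d$ after projection by $\pi_G$. Let $\kappa=c/(10N_0)$, and let $\chi\ge0$ be a Lipschitz function equal to $1$ on $[0,\kappa]$ and to $0$ on $[2\kappa,\infty)$. Move each node $x$ to
\[x':=\sum_y\chi(d_G(x,y))\,y\Big/\sum_y\chi(d_G(x,y))\ \in G .\]
Then $|\pi_G(x'-x)|\leq c/5$. Since $d_G$ satisfies the ultrametric inequality, $x'=y'$ whenever $d_G(x,y)\leq\kappa$. In a good simplex $f_i$ changes the weights by $O(\eps_\si)$, so (\ref{bij}) also holds for the moved nodes. Call the resulting map $u_2$.

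\medskip
\textit{Step 4: reconnecting}. Choose $\varrho\in[\kappa/4,\kappa/2]$ and a unit vector $\ell\in\R^n$, independently and uniformly at random. Order the nodes of each post by the value of $\ell\cdot\pi_Gx$ at their original positions, breaking ties arbitrarily. In each wall of a good simplex, put two edges in the same \textit{block} if they start on the same post $G$, at nodes with $d_G\leq\varrho$. Their terminal nodes then lie on one post, at chain distance at most $\kappa$. So after step 3 all the edges of a block are the same segment. Within each block, replace the pairing of initial and terminal nodes by the increasing one. This gives a new surface, with a map $u_3$.

We claim that in a good $\si$, with probability at least $1-C\eps_\si^2$, every new polygon goes around once. Fix a chamber and put $X=\bigcup X_i$ and $\eps'=C'\eps_\si$, with $C'$ large. Divide $X$ into \textit{groups}, the classes for chains with steps $|\pi_\si(x-y)|\leq\varrho-\eps'$. By (\ref{bij}) each $f_i$ preserves the groups. Transporting a chain into $X_i$ by the maps $f$, we see that the nodes of $X_i$ in one group belong to one block. Consider two events:
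\begin{itemize}
\item[(I)] some $x,y\in X$ satisfy $\big||\pi_\si(x-y)|-\varrho\big|\leq\eps'$;
\item[(II)] some $x,y\in X$ satisfy $|\pi_\si(x-y)|\geq\kappa/8$ and $|\ell\cdot\pi_\si(x-y)|\leq\eps'$.
\end{itemize}
They are independent, and each has probability $O(\eps_\si)$. If (I) fails, the blocks coincide with the groups. If (II) fails, $f_i$ preserves the order of any two nodes in different groups. We can then turn $f_i$ into the increasing pairing of a block by repeatedly exchanging the images of two consecutive inverted nodes. Such nodes are in the same group, and the exchange keeps the property just stated. In both cases, then, the new pairing preserves each group and is increasing on it. The composition around $\si$ is an increasing bijection of a finite ordered set, hence the identity. This proves the claim. Since $\sum\eps_\si^2\leq C$, we can fix $\varrho$ and $\ell$ so that only $O(1)$ good simplices still contain a branch point.

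\medskip
\textit{Step 5: estimates}. Consider $u_1$, $u_2$, $u_3$, or a map of the affine homotopy from $u_1$ to $u_2$. In a good $\si$, by (\ref{bij}) and uniform transversality, each polygon is $C\eps_\si$-close to a uniformly non-degenerate convex polygon parallel to $\tau_\si$, run through one or more times. The oriented planes of its triangles are thus $C\eps_\si$-close to $\tau_\si$. The other simplices contain $O(1)$ triangles altogether. As $\theta$ is Lipschitz, the integral of $\theta(x/|x|,\cdot)^2$ over $u_3$ is $O(1)$.

Next we compare the integrals of $\delta\om$. The simplices that are not good contribute $O(1)$ to each comparison. For $x$ in the convex hull of $\spt\Si\cap\si$ we have $\delta x_\si\cdot(x-x_\si)=O(\delta)$. So by (\ref{cross}), for every unit simple $\xi$,
\begin{equation}\label{crit}
|\vp(x-x_\si,\xi)|\leq C(\eps_\si+|\xi-\tau_\si|).
\end{equation}
By the homotopy formula, the integrals over $u_1$ and $u_2$ differ by $O(\sum\delta\eps_\si)$. This is $O(1)$, because $\delta\leq\eps_\si$. For the other two comparisons write $\om=\iota_{x-x_\si}\vp+\iota_{x_\si}\vp$ in $\si$. By (\ref{crit}) the first term contributes $O(\delta\eps_\si)$, for $\Si$ and for each $u_i$. The second is closed, so its integral depends only on the boundary curves in $\p\si$. As currents, these are the same for $u_2$ and $u_3$. For $\Si$ and $u_1$, the wall $F$ between $\si$ and $\si'$ contributes the integral of a primitive of the constant form $\delta\,\iota_{x_\si-x_{\si'}}\vp$ over the cycle given by $\Si_F$ minus the edges. We can choose a primitive of size $O(\delta)$ that vanishes on $t_F$, so this is $O(\delta\eps_\si)$ by (\ref{wall}). Hence the integrals of $\delta\om$ over $\Si$ and $u_3$ differ by $O(1)$.

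To bound the genus, give the triangles of $u_3$ their Euclidean angles in the good simplices without branch points, and angles $\pi/3$ elsewhere. Consider a vertex all of whose triangles are of the first kind, and let $\eps$ be the largest $\eps_\si$ around it. Projection onto $\tau_\si$ (at a barycentre) or $\tau_G$ (at a node) changes the angles by $O(\eps^2)$, and the projected angles add up to a multiple of $2\pi$. At a barycentre their sum is $2\pi$, by step 4. At a node $x'$ it is $2\pi$ too, because the corner in each $\si$ is within $O(\eps)$ of the corner of $(x'+\tau_G)\cap\si$. The remaining $O(1)$ vertices have bounded angle sums. By Gauss--Bonnet, every component has bounded Euler characteristic.

On the image of $u_3$ we have $\delta|x|=1+O(\delta^2)$, so radial projection onto the sphere costs $O(1)$. Undo the dilation and approximate by a smooth map $u$. For the conformal structure of $u^*g_{\Sp}+\eta g_0$, with $g_0$ any metric and $\eta$ small, $D(u)$ exceeds the area by at most $\delta^2$. Finally, by (\ref{iso}) every component with sufficiently small energy has $|A|\leq D/2\leq\mathcal E$. We discard these components, and boundedly many remain.
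\end{proof}

\section{Reduction to finite dimension}\label{red}

Inequalities of \L ojasiewicz type near particular bubble trees have been proved for harmonic maps, see \cite{Ru} and the references there. Here arbitrary degenerations must be allowed, but the calibration helps. For a map $u$ into $\Sp$, in conformal coordinates $(x,y)$, the integrand of $\mathcal E(u)$ is $\mathfrak e=\frac12|\nabla u|^2-\vp(u,u_x,u_y)$. Since $|u_x\times u_y|\leq|u_x\wedge u_y|\leq\frac12|\nabla u|^2$,
\begin{equation}\label{hopf}
\big|u_x\times u_y-\tfrac12|\nabla u|^2u\big|+\big||u_x|^2-|u_y|^2\big|+|u_x\cdot u_y|\leq C|\nabla u|\,\mathfrak e^{1/2}.
\end{equation}
If $\mathfrak e=0$, then $u_y=u\times u_x$ and $u_x=-u\times u_y$, so $\Delta u=-2u_x\times u_y=-|\nabla u|^2u$. Such an $H^1$ map is weakly harmonic, hence smooth \cite{He}. For bounded $H^1$ maps $v,w$ from a closed surface to $\R^n$, Stokes' theorem gives
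\begin{equation}\label{exp}
A(v+w)-A(v)=3\int\vp(w,v_x,v_y)+O\Big(\int|w||\nabla v||\nabla w|\Big)+A(w).
\end{equation}

We use the structure $\R_{\rm an,exp}$ generated by the exponential and by the restrictions of real-analytic functions to compact boxes. It is o-minimal, and each of its definable germs at $+\infty$ is bounded by an iterate of the exponential \cite{DM}. Let $f$ be a definable $C^1$ function on a bounded open set. By \cite[Theorem 1]{Ku} there is an increasing definable $\Psi$, with $\Psi(0+)=0$, such that $\Psi'(|f-a|)|\nabla f|\geq1$ wherever $|f-a|$ is small and non-zero. The growth bound, applied to the inverse function, gives $\Psi\leq1/L_N$ for some $N$. The definable function $1/L_N-\Psi$ is then non-decreasing near $0$, that is $\Psi'\leq1/h_N$. So
\begin{equation}\label{kur}
|\nabla f|\geq h_N(|f-a|)\quad\text{wherever $|f-a|$ is small.}
\end{equation}

\begin{proof}[\textbf{proof of theorem \ref{loj}}]
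Suppose that the theorem fails. Then there are forms $\vp_\nu\to\vp$, cycles $\Si_\nu$ and numbers $\delta_\nu>0$ with $E(\Si_\nu)\leq\delta_\nu^2$, such that
\begin{equation}\label{contra}
0<b_\nu:=|A(\Si_\nu)-a|\to0,\qquad\delta_\nu=o(h_N(b_\nu))\ \text{ for every }N.
\end{equation}
Here and below, $A$, $E$ and $\mathcal E$ at the index $\nu$ refer to $\vp_\nu$. Note that $\delta_\nu^2=o(b_\nu)$. Proposition \ref{approx} gives maps $u_\nu:S_\nu\to\Sp$ with
\begin{equation}\label{unu}
\mathcal E(u_\nu)+|A(u_\nu)-A(\Si_\nu)|\leq C\delta_\nu^2 .
\end{equation}
In particular $D(u_\nu)\to a$. We pass to subsequences freely, and we fix a small $\eta_0=\eta_0(n)>0$.

\medskip
\textit{Step 1: the limit domain}. Mark three points on each component and pass to a Deligne--Mumford limit. The energy measures converge to a measure on the limiting nodal curve. Suppose that it has an atom of mass $\mathfrak m>\eta_0$. If the atom is at a smooth point, mark the centre and a boundary point of a smallest nearby coordinate disc carrying energy $\eta_0$. In the new limit the atom is replaced by atoms of mass at most $\max(\eta_0,\mathfrak m-\eta_0)$. If it is at a double point, mark a point on the circle of the neck that halves the concentrating energy. This leaves two double points of mass at most $\mathfrak m/2$, and possibly atoms at smooth points, to which the first operation applies. After finitely many operations no atom exceeds $\eta_0$.

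Plumbing coordinates near a stable curve (see \cite[Section 2]{Wo}) give the following description. On the normalization $\tilde S$ of the limit, each double point determines a pair of discs $\{|z_\pm|<1\}$. Let $S^\flat$ be the complement of all these discs. There is a real-analytic family of complex structures $j_\si$, where $\si$ is a finite-dimensional parameter, all equal to $j_0$ near the discs. Let $S(\si,t)$ be obtained from $(S^\flat,j_\si)$ by inserting, for each double point, a neck
\[\{z_+z_-=t,\ |z_\pm|\leq1\}\cong[0,\mathsf T]\times S^1,\qquad|t|=e^{-\mathsf T},\quad s=-\log|z_+|\in[0,\mathsf T].\]
Then $S_\nu=S(\si_\nu,t_\nu)$, with $(\si_\nu,t_\nu)\to0$. We omit the index labelling the necks.

\medskip
\textit{Step 2: convergence}. Away from the centres of the discs, $u_\nu$ converges weakly to a map $u_0\in H^1(\tilde S,\Sp)$. By lower semi-continuity $u_0$ has $\mathfrak e=0$, so it is smooth and harmonic on $\tilde S$. Let $\mu_0$ be the limit of the measures $\frac12|\nabla(u_\nu-u_0)|^2$, and let $\chi\geq0$ be a cut-off function supported away from the centres. Since $\int\chi^3u^*\om=A(\chi u)$, we get from (\ref{exp}) and (\ref{iso})
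\[\int\chi^3d\mu_0=\lim\big(A(\chi u_\nu)-A(\chi u_0)\big)=\lim A\big(\chi(u_\nu-u_0)\big)\leq C\Big(\int\chi^2d\mu_0\Big)^{3/2}.\]
So a compact set of $\mu_0$-measure at most $2\eta_0$ has measure zero. By step 1, $\mu_0=0$.

After shrinking the discs, each neck carries energy at most $2\eta_0$. Let $g(s)$ be the energy of $u_\nu$ on $[s,\mathsf T-s]\times S^1$. If $|g'(s)|\leq\eta_0$, the two boundary circles can be capped by discs in $\Sp$ of energy at most $C|g'(s)|$. Applying (\ref{iso}) to the resulting sphere gives $g\leq2\mathcal E(u_\nu)+C|g'|$. This is trivially true if $|g'(s)|>\eta_0$. Hence
\begin{equation}\label{neck}
g(s)\leq C\delta_\nu^2+Ce^{-s/C}.
\end{equation}
No energy is lost in the necks, so $D(u_0)=a$.

If $\delta_\nu^2\geq\mathsf T_\nu^{-3}$ on some neck, then $g(\mathsf T_\nu/4)\leq C\delta_\nu^2$. We cut at some $s\in[\mathsf T_\nu/4,\mathsf T_\nu/4+1]$ with $|g'(s)|\leq C\delta_\nu^2$, and cap the two ends. This preserves (\ref{unu}). The neck is replaced by its two discs, which we now count as part of $S^\flat$. On the other necks $\delta_\nu^2<\mathsf T_\nu^{-3}$. Summing the square root of (\ref{neck}) over unit cylinders, we see that the means of $u_\nu$ on the circles $s$ and $\mathsf T_\nu-s$ differ by at most $C\mathsf T_\nu\delta_\nu+Ce^{-s/C}$. So $u_0$ takes the same value $q$ at the two centres.

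\medskip
\textit{Step 3: a definable family}. Fix a small $\eta=\eta(n)>0$. Shrink the remaining discs, so that $u_0$ is very close to the corresponding constant $q$ on each of them and lemma \ref{dpw} applies to its boundary values. The harmonic maps $v$ of that lemma satisfy, for all $\R^n$-valued $w$,
\begin{equation}\label{hardy}
\int_{\rm neck}|\nabla v|^2|w|^2\leq\frac\eta4\Big(\int_{\rm neck}|\nabla w|^2+\int_{\p({\rm neck})}|w|^2\Big).
\end{equation}
Indeed, on a unit cylinder at distance $d$ from the ends, $\|w\|_{L^4}^2$ is at most $C(1+d)$ times the bracket, and we can sum using (\ref{decay}). The same holds on the discs, both for $v$ and for $u_0$. If $u$ has the same boundary values as a harmonic map $v$, then $2D(u)-2D(v)=\int|\nabla w|^2-|\nabla v|^2|w|^2$, where $w=u-v$. So (\ref{hardy}) makes $v$ the unique minimizer. In particular, on the discs, lemma \ref{dpw}(ii) returns $u_0$ when given the boundary values of $u_0$.

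Let $\Pi$ be a large multiple of the $L^2(S^\flat,\R^n)$-projection onto the span of sufficiently many Neumann eigenfunctions, and put $\|w\|^2=\int|\nabla w|^2+|\Pi w|^2$. The embeddings of $H^1(S^\flat)$ in $L^2(S^\flat)$ and in $L^2(\p S^\flat)$ are compact. We can therefore choose $\Pi$ so that
\begin{equation}\label{hardy2}
\int|\nabla v|^2|w|^2\leq\eta\|w\|^2
\end{equation}
on $S(\si,t)$ for small $(\si,t)$, and on $\tilde S$, whenever $v$ is $H^2$-close to $u_0$ on $S^\flat$ and is given by lemma \ref{dpw} elsewhere. For $p=(y,\si,t)$, with $y$ in the range of $\Pi$ and near $\Pi u_0$, consider
\[G_p(u):=D(u)+\tfrac12|\Pi u-y|^2,\qquad u:S(\si,t)\to\Sp .\]

We look for a critical point $v$, of the form $(u_0+\xi)/|u_0+\xi|$ on $S^\flat$, with $\xi\in H^2(S^\flat,u_0^*T\Sp)$. The conditions are the Euler--Lagrange equation on $S^\flat$ and the matching of normal derivatives,
\[\p_{\mathbf n}v+\mathcal N(v|_{\p S^\flat},t,t',l)=0,\]
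where $t'=\mathsf Tt$ and $l=1/\mathsf T$. Both expressions are tangent to $\Sp$ at $v$, so we may project them onto $u_0^*T\Sp$. Treat $t$, $t'$ and $l$ as independent variables. We get a real-analytic equation with values in $L^2(S^\flat)\times H^{1/2}(\p S^\flat)$, which is solved by $\xi=0$ at $(y,\si,t,t',l)=(\Pi u_0,0,0,0,0)$.

Its linearization in $\xi$ at this point is invertible. In fact, if we extend $\xi$ over the discs as a Jacobi field, the linearization is the operator on $\tilde S$ associated with the quadratic form $\|\xi\|^2-\int|\nabla u_0|^2|\xi|^2$. By (\ref{hardy2}) this form is coercive, so there is a unique $H^1$ solution for any data. Subtract from it a field in $H^2(S^\flat)$ with zero trace and the prescribed normal derivative, extended by zero. The remainder solves an elliptic equation on $\tilde S$ with $L^2$ right-hand side, so it belongs to $H^2$.

The implicit function theorem now gives $v=v_p$. By lemma \ref{dpw}, $f(p):=G_p(v_p)$ is a real-analytic function of $(y,\si,t,t',l)$, equal to $D(u_0)=a$ at the base point. On each neck substitute
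\[t=e^{-1/\varrho^2+i\vartheta},\qquad t'=t/\varrho^2,\qquad l=\varrho^2,\qquad0<\varrho<\varrho_0,\quad|\vartheta|<2\pi .\]
In the variables $(y,\si,\varrho,\vartheta)$ the function $f$ is smooth and definable on a bounded open set. It therefore satisfies (\ref{kur}) for some $N$.

\medskip
\textit{Step 4: comparison}. Let $u:S(\si,t)\to\Sp$ be any $H^1$ map, $v=v_p$ and $w=u-v$. From the Euler--Lagrange equation and $v\cdot w=-\frac12|w|^2$,
\[G_p(u)-f(p)=\tfrac12\|w\|^2-\tfrac12\int\big(|\nabla v|^2+v\cdot\Pi^*(\Pi v-y)\big)|w|^2 .\]
Near the base point $\Pi^*(\Pi v-y)$ is uniformly small, so (\ref{hardy2}) gives
\begin{equation}\label{conv}
\tfrac14\|w\|^2\leq G_p(u)-f(p)\leq\|w\|^2 .
\end{equation}
In particular $f(p)$ is the minimum of $G_p$.

Now take $u=u_\nu$ and $p=p_\nu=(\Pi u_\nu,\si_\nu,t_\nu)$. Both $G_p(u)=D(u)$ and $f(p)$ tend to $a$, so $\|w\|\to0$. By (\ref{hopf}), $|\vp(w,v_x,v_y)|\leq C|w||\nabla v|(\mathfrak e^{1/2}+|w||\nabla v|)$, where $\mathfrak e$ refers to $v$. Together with (\ref{exp}), (\ref{iso}) and (\ref{hardy2}) this gives, for $\eta$ small and $\nu$ large,
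\[|A(u)-A(v)|\leq\tfrac12\mathcal E(v)+\tfrac18\|w\|^2 .\]
On the other hand (\ref{conv}) gives $\frac14\|w\|^2\leq D(u)-D(v)=\mathcal E(u)-\mathcal E(v)+A(u)-A(v)$. Hence
\begin{equation}\label{small}
\|w\|^2+\mathcal E(v)\leq C\delta_\nu^2,\qquad|f(p_\nu)-A(\Si_\nu)|\leq C\delta_\nu^2 .
\end{equation}

It remains to bound $\nabla f$ at $p_\nu$. Since $f$ is a minimum, its derivatives are those of $G_p$ with the map $v$ held fixed. First, $|\p_yf|=|\Pi w|\leq C\delta_\nu$. The derivative of $D$ with respect to the complex structure is linear in $|v_x|^2-|v_y|^2$ and $v_x\cdot v_y$, so $|\p_\si f|\leq C\delta_\nu$ by (\ref{hopf}) and (\ref{small}). A change of $\mathsf T$ or $\vartheta$ is realized by stretching or twisting uniformly the middle third of the neck. On that third $\int|\nabla v|^2\leq C/\mathsf T$, by (\ref{decay}). So
\[|\p_{\mathsf T}f|+|\p_\vartheta f|\leq\frac C{\mathsf T}\int_{\rm middle\ third}|\nabla v|\,\mathfrak e^{1/2}\leq C\,\mathsf T^{-3/2}\delta_\nu .\]
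As $|d\mathsf T/d\varrho|=2\mathsf T^{3/2}$, we conclude that $|\nabla f(p_\nu)|\leq C\delta_\nu$. By (\ref{small}) we have $|f(p_\nu)-a|\geq b_\nu/2$. Then (\ref{kur}) gives $h_N(b_\nu)\leq C\delta_\nu$, which contradicts (\ref{contra}).
\end{proof}

\section{Proof of the result}\label{proof}

Embed $\mathcal M$ isometrically in some $\R^n$, and extend each $\psi_x$ by orthogonal projection onto $T_x\mathcal M$. We work in a small ball, where $\psi$ is H\"older continuous with exponent $2\gamma$. Constants may now depend on $T$ and $\psi$. Put $\mu=\|T\|$ and $k=m-3$, and let $v^\perp$ be the component of a vector $v$ normal to $\vec T$.

For $x\in\spt T$ the function $1-\psi_x$ is non-negative on the Grassmannian. On $B_r(x)$ its value at $\vec T$ is $O(r^{2\gamma})$, so its gradient there is $O(r^\gamma)$. The identity $T(d\iota_X\psi_x)=0$ then reads
\begin{equation}\label{first}
\Big|\int\operatorname{div}_{\vec T}X\,d\mu\Big|\leq Cr^\gamma\int|DX|\,d\mu
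\end{equation}
for $C^1$ vector fields $X$ that vanish outside $B_r(x)$. Let $\chi_0(x)=c_m(1-|x|^2)_+^4$, with $c_m$ such that $\chi_0$ has integral $4\pi$ on $\R^m$, and let $I(r)=\int\chi_0((x'-x)/r)\,d\mu(x')$. We apply (\ref{first}) to $X=\chi_0((x'-x)/r)(x'-x)$ and obtain
\[rI'-mI=\frac{8c_m}{r^2}\int\Big(1-\frac{|x'-x|^2}{r^2}\Big)_+^3|(x'-x)^\perp|^2d\mu+O\big(r^\gamma(I+rI')\big).\]
It follows first that $r^{-m}I$ is bounded. Next, for $C_0$ large, the function $\Theta(x,r):=r^{-m}I(r)+C_0r^\gamma$ is increasing in $r$, and
\begin{equation}\label{W}
W(x,r):=\Theta(x,20r)-\Theta(x,r)\geq\frac1C\Big(r^\gamma+r^{-m-2}\int_{B_{10r}(x)}|(x'-x)^\perp|^2d\mu\Big).
\end{equation}
The limit $\Theta(x,0)$ is $4\pi$ times the density of $T$ at $x$.

\begin{lem}\label{slice}
Let $x_0,\dots,x_k\in\spt T$ lie in a ball of radius $r$, and assume that $|(x_1-x_0)\wedge\dots\wedge(x_k-x_0)|\geq(\rho r)^k$. Put $\delta^2=\sum_iW(x_i,r)$. Then there are a constant $3$-form $\vp$ of comass at most $1$ and an integral $2$-cycle $\Si$ in $\Sp$ such that
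\[E(\Si)+|A(\Si)-\Theta(x_0,r)|\leq C_\rho\,\delta^2 .\]
\end{lem}

\begin{proof}[\textbf{proof of lemma \ref{slice}}]
Translate $x_0$ to the origin and dilate by $1/r$. Constants may depend on $\rho$. Let $e_1,\dots,e_k$ be an orthonormal basis of the span $V$ of the $x_i$. Write $x=y+z$ with $y\in V$ and $z\perp V$, and put $s=|z|$ and $e_{k+1}=z/s$. By (\ref{W}) and the independence of the points,
\[\beta^2:=r^\gamma+|z^\perp|^2+\sum_{i\leq k}|e_i^\perp|^2\quad\text{satisfies}\quad\int_{B_8}\beta^2d\mu\leq C\delta^2 .\]
Take $\vp=\psi_{x_0}(e_1,\dots,e_k,\cdot,\cdot,\cdot)$. Let $P(x)=(y,s)$, $\pi(x)=z/s$ and $U=\{|y|<2,\ 1<s<2\}$. For almost every $(y,s)\in U$ the current $\pi_*\langle T,P,(y,s)\rangle$ is an integral $2$-cycle in $\Sp$. Denote its values of $A$ and $E$ by $A(y,s)$ and $E(y,s)$.

Consider a point of $P^{-1}(U)$ at which $\beta$ is small. There
\[\vec T=(1+O(\beta^2))\,(e_1+v_1)\wedge\dots\wedge(e_{k+1}+v_{k+1})\wedge\tau ,\]
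where $\tau$ is the unit tangent of the slice, and the vectors $v_i=O(\beta)$ are orthogonal to $\tau$ and to $e_1,\dots,e_{k+1}$. As $(1-\psi_{x_0})^{1/2}$ is Lipschitz, $\theta(e_{k+1},\tau)\leq C\beta$. Then (\ref{cross}) gives $|\vp(v_i,\tau)|\leq C\beta^2$. For any $k$-form $\alpha$ on $U$ we obtain
\begin{equation}\label{two}
s^2\big(P^*(dy\wedge ds)\wedge\pi^*\om\big)(\vec T)=1+O(\beta^2),\qquad\big|(P^*\alpha\wedge\pi^*d\om)(\vec T)\big|\leq C|\alpha|\beta^2 .
\end{equation}
These bounds, and the one on $\theta$, are trivial where $\beta$ is not small. The coarea formula gives $\int_UE\leq C\delta^2$. For $\alpha$ compactly supported, $\int_UA\,d\alpha=\pm T(P^*\alpha\wedge\pi^*d\om)$. So by (\ref{two}) the function $A$ has total variation at most $C\delta^2$. If $\bar A$ is its mean, Poincar\'e's inequality gives $\int_U|A-\bar A|\leq C\delta^2$. Hence some slice $\Si$ satisfies $E(\Si)+|A(\Si)-\bar A|\leq C\delta^2$.

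To identify $\bar A$, choose $\zeta\in C_c^\infty(1,2)$ with $\int\zeta s^2ds=1$, and put
\[\chi_1(y,s)=\zeta(s)\int_0^\infty\chi_0(y,s')s'^2ds',\qquad\phi(y,s)=\int_0^1(\chi_0-\chi_1)(y,ts)\,t^2dt .\]
Then $\int\chi_1s^2\,dy\,ds=1$. The function $\phi$ is $C^2$ in $(y,s^2)$, vanishes unless $|y|\leq1$ and $s\leq2$, and solves $3\phi+s\p_s\phi=\chi_0-\chi_1$. Since $|(\nabla\phi)^\perp|\leq C\beta$,
\[\operatorname{div}_{\vec T}(\phi z)=\Big(3+\sum_{i\leq k}|e_i^\perp|^2\Big)\phi+z\cdot\nabla\phi-z^\perp\cdot(\nabla\phi)^\perp=\chi_0-\chi_1+O(\beta^2).\]
By (\ref{first}) and (\ref{two}) we conclude that
\[\Theta(x_0,r)=\int\chi_1d\mu+O(\delta^2)=\int_U\chi_1s^2A\,dy\,ds+O(\delta^2)=\bar A+O(\delta^2).\qedhere\]
\end{proof}

The covering in the following proof is modelled on the quantitative stratification of J. Cheeger and A. Naber \cite{CN}.

\begin{proof}[\textbf{proof of theorem \ref{main}}]
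Choose a locally finite set of numbers $a\geq0$ such that the intervals of centre $a$ and radius $b_0(a)/8$ cover $[0,\infty)$, where $b_0(a)$ is given by theorem \ref{loj}. The part of $\spt T$ in our ball is covered by countably many sets
\[X=\{x\in\spt T:\ |\Theta(x,r)-a|\leq b_0/4\ \text{ for all }r\leq r_0\}.\]
It is enough to treat one of them. Write $h=h_N$. Fix $\rho\leq1/20$ and put $r_j=\rho^jr_0$ and $b_j(x)=\Theta(x,r_j)-a$ for $j\ge1$. Say that the index $j$ is \textit{slow} at $x\in X$ if
\[W(x,r_j)\leq\kappa\,h(|b_j(x)|)^2,\qquad\kappa:=\frac1{5(k+1)C_\rho}.\]

\textit{Step 1}. We claim that, in any ball of radius $r_j$, the points of $X$ at which $j$ is slow lie within distance $\rho r_j$ of an affine $(k-1)$-plane. If not, we can choose $k+1$ of them, each at distance more than $\rho r_j$ from the affine span of the previous ones. They satisfy the hypothesis of lemma \ref{slice}, which does not depend on their order. Label them so that $b=|b_j(x_i)|$ is largest for $i=0$. Note that $b>0$, because $W>0$. The lemma gives a cycle with
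\[E(\Si)+|A(\Si)-\Theta(x_0,r_j)|\leq h(b)^2/5\leq b/5 .\]
Then $b/2\leq|A(\Si)-a|\leq b_0$ and $E(\Si)<h(b/2)^2$, against theorem \ref{loj}.

\medskip
\textit{Step 2}. Let $X_J$ be the set of $x\in X$ at which at most $\rho J$ of the indices $1,\dots,J$ are not slow. Divide $X_J$ into at most $2^J$ parts, according to which indices are slow, and cover each part inductively. By step 1, a ball of radius $r_j$ can be replaced by $C_1\rho^{-(k-1)}$ balls of radius $r_{j+1}$ if $j$ is slow. Otherwise $C_1\rho^{-n}$ balls suffice. Here $C_1=C_1(n)$. So $X_J$ is covered by $C(2C_1)^J\rho^{-(k-1+n\rho)J}$ balls of radius $r_{J+1}$. The set $Z_\rho$ of points that belong to infinitely many $X_J$ therefore has Hausdorff dimension at most
\[k-1+n\rho+\frac{\log(2C_1)}{\log(1/\rho)} .\]
Hence $Z=\bigcap_\rho Z_\rho$ has dimension at most $k-1=m-4$.

\medskip
\textit{Step 3}. Let $x\in X\setminus Z_\rho$ for some $\rho$. Constants may now depend on $x$ and $\rho$. For all large $J$, more than $\rho J$ of the indices $j\leq J$ are not slow. For such an index $j\ge2$,
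\begin{equation}\label{fast}
b_{j-1}-b_j\geq W(x,r_j)>\kappa\,h(|b_j|)^2 .
\end{equation}
The sequence $b_j$ is strictly decreasing and convergent, so (\ref{fast}) forces $b_j\downarrow0$. The density at $x$ is thus $a/4\pi$, which proves the last assertion of the theorem.

Let $\mathcal I_i=\{j:\ 2^{-i-1}<b_j\leq2^{-i}\}$. By (\ref{fast}), $\mathcal I_i$ contains at most $Cn_i$ indices that are not slow, where $n_i=2^{-i}/h(2^{-i})^2$. Since $n_{i+1}/n_i\to2$, the same bound holds for the initial segment $\{j:\ b_j>2^{-i-1}\}$. A fraction $\rho$ of this segment is not slow, so $\#\mathcal I_i\leq Cn_i$. By Cauchy--Schwarz
\[\sum_j(b_j-b_{j+1})^{1/2}\leq\sum_i\big(2^{-i}\,\#\mathcal I_i\big)^{1/2}\leq C\sum_i\frac{2^{-i}}{h(2^{-i})}<\infty,\]
because $1/h$ is integrable. Therefore $\sum_jW(x,r_j)^{1/2}<\infty$.

Let $\alpha$ be a smooth $m$-form supported in $B_1$, and $\mathsf x$ the position vector. Since $\p T=0$, for $r_{j+1}\leq r\leq r_j$ we have, by (\ref{W}),
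\[\Big|r\frac d{dr}T_{x,r}(\alpha)\Big|=|T_{x,r}(\iota_{\mathsf x}d\alpha)|\leq C\int_{B_1}|\mathsf x^\perp|\,d\|T_{x,r}\|\leq CW(x,r_j)^{1/2}.\]
So $T_{x,r}(\alpha)$ has finite variation and converges as $r\to0$. By scaling, the same is true for every compactly supported $\alpha$.
\end{proof}

\appendix
\section{Appendix}

We describe the small harmonic maps from a neck $\{z_+z_-=t\}$ to $\Sp$ by the loop group method of J. Dorfmeister, F. Pedit and H. Wu \cite{DPW}. The use of this method across a degenerating neck, with $t$ and $t\log t$ as separate variables, is due to M. Traizet \cite{Tr}. The two boundary circles are parametrized by $z_+$ and $z_-$, and derivatives are taken in the cylindrical metric.

\begin{lem}[\textbf{the neck depends analytically on its data}]\label{dpw}
Let $q\in\Sp$. There are real-analytic maps $\mathcal N$ and $\mathcal D$ of $(g,t,t',l)$, defined for $g$ near the constant $q$ in $H^{3/2}(S^1,\Sp)^2$ and $(t,t',l)$ near $0$ in $\C\times\C\times\R$, with the following properties. The values of $\mathcal D$ are real, and those of $\mathcal N$ lie in $H^{1/2}(S^1,\R^n)^2$ and are tangent to $\Sp$ along $g$.
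\begin{itemize}
\item[(i)] If $|t|=e^{-\mathsf T}$, $t'=\mathsf Tt$ and $l=1/\mathsf T$, there is a harmonic map $v$ on the neck with boundary values $g$, outer normal derivative $\mathcal N$ and energy $\mathcal D$. It satisfies
\begin{equation}\label{decay}
\|\nabla v(s,\cdot)\|_{L^4(S^1)}\leq\eps\,(e^{-s}+e^{s-\mathsf T}+1/\mathsf T),
\end{equation}
where $\eps\to0$ as $(g,t)\to(q,0)$.
\item[(ii)] If $t=t'=l=0$, the same holds on the two discs $\{|z_\pm|\leq1\}$, with the bound $\eps|z_\pm|$.
\end{itemize}
\end{lem}

\begin{proof}[\textbf{proof of lemma \ref{dpw}}]
\textit{Step 1}. Write $\mathfrak{so}(n)=\mathfrak k\oplus\mathfrak p$, where $\mathfrak k$ annihilates $q$ and $\mathfrak p\cong T_q\Sp$ is its orthogonal complement. A \textit{loop} is an absolutely convergent series $X=\sum X_j\la^j$, with $X_j\in\mathfrak k\otimes\C$ for even $j$ and $X_j\in\mathfrak p\otimes\C$ for odd $j$. We also allow the entries to lie in a Banach space of functions. Put $X^*=\sum\bar X_{-j}\la^j$, and call $X$ \textit{real} if $X^*=X$.

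Every loop is uniquely the sum of a real loop and of a loop without negative powers whose constant term is in $i\mathfrak k$. By the inverse function theorem, a product $\Phi$ of exponentials of small loops factors as $\Phi=FB$, where $F$ and $B$ are exponentials of small loops of these two kinds. The factors are real-analytic in $\Phi$, also for entries in the algebra $H^{3/2}(S^1)$. Put $\mathcal U(\Phi)=F|_{\la=1}\,q$.

Suppose that $\Phi=FB$ is holomorphic in a variable $\zeta$, with $F$ real and $B$ as above, and that $\xi=\Phi^{-1}\p_\zeta\Phi$ has no powers below $\la^{-1}$. The form $F^{-1}dF=B\xi B^{-1}d\zeta-dB\,B^{-1}$ is real. It thus equals $\la^{-1}\alpha+\alpha_0+\la\bar\alpha$, where $\alpha=B_0\xi_{-1}B_0^{-1}d\zeta$ and $B_0=B|_{\la=0}$. For $v=F|_{\la=1}\,q$ we get
\begin{equation}\label{dv}
dv=2F|_{\la=1}\Re\big(B_0\xi_{-1}B_0^{-1}d\zeta\big)\,q .
\end{equation}
The coefficient of $\la^{-1}$ in the Maurer--Cartan equation is $d\alpha+[\alpha_0\wedge\alpha]=0$. This says that $v$ is harmonic.

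\medskip
\textit{Step 2}. For $j\geq0$ put $e_j=z_+^j$ and $e_{-j}=z_-^j$. Let $\mathcal A^r$ be the space of series $\sum c_je_j$ with $\sum(1+|j|)^{2r}|c_j|^2<\infty$, multiplied according to the rule $z_+z_-=t$. For $r=\frac12$ and $r=\frac32$ the product $\mathcal A^{3/2}\times\mathcal A^r\to\mathcal A^r$ is bounded and holomorphic in $t$ for $|t|<1$, since it is dominated by the convolution of the $|c_j|$. The operator $\p e_j=-je_j$ is a derivation. It equals $\p_\zeta$ if $z_+=e^{-\zeta}$ and $\zeta=s+i\vartheta$.

Take $\mathsf a\in\mathfrak p$, and $f\in\mathcal A^{3/2}\otimes\mathfrak p$ with no $e_0$ term. The unknowns are two loops containing only powers $\la^j$ with $j\leq-2$: a constant loop $\Gamma$, and a loop $Y$ with entries in $\mathcal A^{3/2}$ and no $e_0$ term. Put $X=\la^{-1}f+Y$ and $K=\mathsf a(\la^{-1}-\la)+\mathcal L\Gamma$, where
\[\mathcal L\Gamma=\Gamma-\Gamma^*-2i\big(\Im\Gamma(1)\big)_{\mathfrak k}-i(\la+\la^{-1})\big(\Im\Gamma(1)\big)_{\mathfrak p}.\]
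Then $iK$ is a real loop and $K(1)=0$. We require that
\[\xi:=e^{-X}Ke^X+e^{-X}\p e^X\]
have no powers below $\la^{-1}$. The linearization of this equation at the origin is $(Y,\Gamma)\mapsto\p Y+\Gamma$. This is an isomorphism onto the loops with entries in $\mathcal A^{1/2}$ and powers $j\leq-2$. So $Y$ and $\Gamma$ are real-analytic functions of $(f,\mathsf a,t)$. They vanish when $f=\mathsf a=0$, and vanish to second order at the origin.

For $t=0$ the $e_0$ coefficient is multiplicative, so that of $\xi$ is $K$. This forces $\Gamma=0$. Hence $\Gamma=(\Re t)\Gamma_1+(\Im t)\Gamma_2$, with $\Gamma_1$ and $\Gamma_2$ analytic. Substitute $\mathsf a=l\,\mathsf b$ with $\mathsf b\in\mathfrak p$, and define
\[\hat K=\mathsf b(\la^{-1}-\la)+\mathcal L\big((\Re t')\Gamma_1+(\Im t')\Gamma_2\big).\]
This is a small loop, analytic in $(f,\mathsf b,t,t',l)$. In case (i) it equals $\mathsf TK$.

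\medskip
\textit{Step 3}. In case (i) apply step 1 to $\Phi=e^{\zeta K}e^X=e^{i\vartheta K}\,e^{(s/\mathsf T)\hat K}e^X$. The first factor is real and equals the identity at $\la=1$. So for $\mathsf c\in\mathfrak p$ the map
\[v=e^{\mathsf c}\,\mathcal U\big(e^{(s/\mathsf T)\hat K}e^X\big)\]
is single-valued and harmonic on the neck. Its boundary values are
\[g_+=e^{\mathsf c}\,\mathcal U\big(e^{X(z_+,\,t\bar z_+)}\big),\qquad g_-=e^{\mathsf c}\,\mathcal U\big(e^{\hat K}e^{X(t\bar z_-,\,z_-)}\big).\]
These formulas make sense, and are analytic with values in $H^{3/2}$, for all small $(\mathsf c,\mathsf b,f,t,t',l)$. In case (ii) we have $K=0$, and by step 1 they define harmonic maps on the two discs. Write $f=f_+(z_+)+f_-(z_-)$. The differential of $(g_+,g_-)$ in $(\mathsf c,\mathsf b,f)$ at the origin is
\[\big((\mathsf c+2\Re f_+)q,\ (\mathsf c+2\mathsf b+2\Re f_-)q\big),\]
an isomorphism onto $H^{3/2}(S^1,T_q\Sp)^2$. So $(\mathsf c,\mathsf b,f)$ are analytic functions of $(g,t,t',l)$.

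Define $\mathcal N$ by evaluating (\ref{dv}), multiplied by $e^{\mathsf c}$, on the outer normals of the two circles. It is analytic with values in $H^{1/2}$, and tangent to $\Sp$ along $g$. The coefficient $\xi_{-1}$ is small in $\mathcal A^{1/2}$, and its $e_0$ term is $l\,\mathsf b+O(|t|)$. Since $H^{1/2}(S^1)\subset L^4(S^1)$, formula (\ref{dv}) gives (\ref{decay}) and its analogue on the discs. Finally let $g_\varsigma$, $0\leq\varsigma\leq1$, be the segment from $q$ to $g$ in an analytic chart, and put
\[\mathcal D=\int_0^1\big\langle\mathcal N(g_\varsigma,t,t',l),\p_\varsigma g_\varsigma\big\rangle_{L^2}\,d\varsigma .\]
This is analytic. In cases (i) and (ii) it is the energy of $v$, by the first variation formula, because $v\equiv q$ when $g\equiv q$.
\end{proof}

\end{document}
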